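\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\Si}{\Sigma}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\del}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\bn}{\bar\nabla}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\s}{\sigma}
\newcommand{\vr}{\varrho}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\oW}{\mathring{\mathcal{W}}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
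\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[CMC annuli with free boundary]{Rotational symmetry of constant mean curvature annuli with free boundary in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a free boundary counterpart of the Pinkall-Sterling conjecture: an embedded annulus of constant mean curvature with free boundary in the Euclidean unit ball is rotationally symmetric, provided that its mean convex side meets the sphere in two disks. This condition cannot be dropped. For minimal annuli it is no restriction, so we also obtain a new proof of the uniqueness of the critical catenoid. The proof is a two-point maximum principle in which inscribed balls are replaced by a family of convex bodies adapted to the boundary condition.
\end{abstract}

\maketitle

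\section{Introduction}

A surface which divides a ball into two parts of prescribed volume, and is stationary for the area, has constant mean curvature (CMC) and meets the sphere perpendicularly. The classification of such surfaces began with Nitsche \cite{Nitsche}, who proved that those of disk type are flat disks or spherical caps. The same conclusion holds for the stable ones, see \cite{WangXia} and the references there.

A guiding principle, which Scheuer-Wang-Xia \cite{SWX} used to find the quermassintegrals of free boundary hypersurfaces, is that theorems on closed hypersurfaces of the sphere should have free boundary counterparts in the ball. Among the open instances they list is the counterpart of Lawson's conjecture. In the closed case that conjecture was proved by Brendle \cite{Brendle}, and Andrews-Li \cite{AndrewsLi} then settled its extension to constant mean curvature, the conjecture of Pinkall-Sterling \cite{PinkallSterling}:
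\begin{center}{\it Every embedded CMC torus in $\bbS^3$ is rotationally symmetric.}\end{center}
The corresponding question in the ball goes back to Nitsche \cite{Nitsche} and Wente \cite{Wente}:
\begin{center}{\it Is an embedded CMC annulus with free boundary in the ball rotationally symmetric?}\end{center}
For minimal annuli this is the critical catenoid conjecture of Fraser-Li \cite{FraserLi}, which was recently proved by Parise-Zhu \cite{PariseZhu}. For non-zero mean curvature, Cerezo-Fern\'andez-Mira \cite{CFM} found counterexamples. We show that such examples are confined to one of two possible topological configurations, and that in the other one the answer is positive for every value of the mean curvature.

\begin{defn}\label{Def}
A \emph{free boundary annulus} is a smooth, compact, embedded annulus $\Si\subset\bar\B^3$ with $\Si\cap\bbS^2=\del\Si$, which meets $\bbS^2$ perpendicularly. Suppose that $\Si$ has constant mean curvature. Of the two components of $\bar\B^3\setminus\Si$ we choose one, $\hS$, such that
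\[H=\tfrac12(\ka_1+\ka_2)\geq0\]
with respect to the unit normal $\nu$ pointing out of $\hS$. We call $\Si$ a \emph{bridge} if $\hS\cap\bbS^2$ consists of two disks, and a \emph{ring} if $\hS\cap\bbS^2$ is an annulus.
\end{defn}

Here $\ka_1\geq\ka_2$ are the principal curvatures, with the sign that makes them positive on the boundary of a ball. If $H>0$, then $\hS$ is determined, and $\Si$ is either a bridge or a ring. If $H=0$, then both choices of $\hS$ are allowed, and one of them makes $\Si$ a bridge. Our main result is the following.

\begin{thm}\label{Main}
Every bridge is rotationally symmetric about a line through the origin. It is a piece of an unduloid if $H>0$, and it is the critical catenoid if $H=0$. The spherical radii $\alpha_1,\alpha_2$ of the two disks of $\hS\cap\bbS^2$ are less than $\arccot H$ and satisfy
\[\alpha_1=\alpha_2\qquad\text{or}\qquad\alpha_1+\alpha_2=\arccot H.\]
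\end{thm}

No symmetry, stability, curvature bound or unknottedness is assumed.

\begin{rem}
(i) There are bridges with arbitrarily many necks. Indeed, if $r(z)$ is the profile of a non-cylindrical unduloid with a neck at $z=0$, then $r-zr'$ has arbitrarily large zeros $z_0$, and for large $z_0$ the piece $|z|\leq z_0$ is a bridge after rescaling.

(ii) The examples of \cite{CFM} show that the theorem does not extend to rings. We do not classify the rings here.
\end{rem}

The theorem follows from a sharp geometric inequality. It says that at every point of $\Si$ the inner tangent ball of curvature $\ka_1$ has no point of $\Si$ in its interior.

\begin{thm}\label{Ineq}
Let $\Si$ be a CMC free boundary annulus. Suppose that at one point the geodesic curvature of $\del\Si\subset\bbS^2$ with respect to $\nu$ is at least $H$. Then
\begin{equation}\label{Noncollapse}
2\ip{x-y}{\nu(x)}\leq\ka_1(x)\,|x-y|^2\qquad\forall x,y\in\Si.
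\end{equation}
\end{thm}

\begin{cor}\label{Main-Cor}
A CMC free boundary annulus is a bridge if and only if the geodesic curvature of its boundary is at least $H$ at some point. An annulus which is not rotationally symmetric is a ring with $H>0$, and its boundary has geodesic curvature less than $H$ everywhere.
\end{cor}

Our method is the maximum principle for functions of two points, which Andrews \cite{Andrews} applied to the inscribed radius and on which \cite{Brendle,AndrewsLi} are based. Put $\la=\ka_1-H$ and $\vr=\frac12|x-y|^2$, and consider
\begin{equation}\label{Z-intro}
Z(x,y)=H\vr+\la(x)P(\vr)-\ip{x-y}{\nu(x)}.
\end{equation}
Brendle and Andrews-Li take $P=K\vr$ with a constant $K>1$ and lower $K$ until $Z$ acquires a non-trivial zero. In the ball this fails. If both points lie on $\del\Si$, the outward derivative of $Z$ in $x$ equals $-(K-1)\la\vr$, which is compatible with a minimum.

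We therefore let $P$ be nonlinear. Comparison functions of the distance are familiar from the work of Andrews-Clutterbuck \cite{AndrewsClutterbuck}. The difficulty here is that the interior and the boundary impose opposite requirements on $P$. Both are met by the curves
\[\vr=a\,(2K+K^{-2}-3),\qquad P=a\,(K^2+2K^{-1}-3),\qquad K\geq1,\]
where $a>0$ is a parameter. Even for this $P$, the derivative at a boundary point $x$ has the wrong sign when $y$ lies in a thin layer along the sphere. We construct a barrier, which shows that $Z(x,\cdot)$ has no zero in exactly this layer.

Let us mention some further related work. Parise-Zhu \cite{PariseZhu} show that the coordinate functions of an embedded minimal annulus are first Steklov eigenfunctions, and then apply a theorem of Fraser-Schoen \cite{FraserSchoen}. This strategy had been carried out before under symmetry assumptions, e.g. in \cite{KusnerMcGrath}. It is tied to $H=0$, since otherwise the coordinates are not harmonic, and we do not use these results. Souam \cite{Souam} showed that for minimal annuli it suffices to assume that the boundary curves are embedded, while non-rotational immersed examples were constructed in \cite{FHM}. For $H\neq0$, Delaunay annuli have been characterised by a pointwise pinching condition in \cite{BCP}.

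In Section~\ref{Annuli} we study the principal curvatures of a free boundary annulus. In Section~\ref{TwoPoint} we analyse the zeros of the two-point function, and in Section~\ref{Proofs} we deduce the main results. Two elementary inequalities are proved in Appendix~A.

\section{Free boundary annuli}\label{Annuli}

\subsection*{Notation and basic identities}
From now on $\Si$, $\hS$, $\nu$ and $H\geq0$ are as in Definition~\ref{Def}. The Euclidean derivative is $\bn$, while $\n$ and $\Delta$ refer to $\Si$, and $v^\top$ is the tangential part of a vector $v$. The Weingarten operator is $\cW(v)=\bn_v\nu$. Its trace-free part $\oW$ has the eigenvalues $\pm\la$, so that
\[\ka_1=H+\la,\qquad\ka_2=H-\la,\qquad|\oW v|=\la|v|.\]
The outward conormal of $\del\Si$ is $\mu=x$. For a function $F$ on $\R^3$ we have
\begin{equation}\label{Laplace}
\Delta F=\tr_\Si\bn^2F-2H\ip{\bn F}{\nu},
\end{equation}
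where $\tr_\Si$ is the trace over the tangent plane. For fixed $y\in\R^3$, the functions
\[\vr=\tfrac12|x-y|^2,\qquad\ell=\ip{x-y}{\nu(x)}\]
of $x\in\Si$ satisfy, by \eqref{Laplace} and the Codazzi equation,
\begin{equation}\label{Basic}
\Delta\vr=2-2H\ell,\qquad\n\ell=\cW(x-y)^\top,\qquad\Delta\ell=2H-2(H^2+\la^2)\ell.
\end{equation}
We also write
\[u=\ip{x}{\nu},\qquad\s(x)=\tfrac12(1-|x|^2).\]

\subsection*{The principal curvatures}
The first lemma is a well-known consequence of the holomorphicity of the Hopf differential.

\begin{lemma}\label{Hopf}
The function $\la$ is positive and smooth on $\Si$, and
\begin{equation}\label{Simons}
\Delta\log\la=2(H^2-\la^2)\quad\text{in }\Si,\qquad\n_\mu\la=-2\la\quad\text{along }\del\Si.
\end{equation}
Either $\oW\mu=-\la\mu$ along all of $\del\Si$, or $\oW\mu=\la\mu$ along all of $\del\Si$. The geodesic curvature of $\del\Si\subset\bbS^2$ is $H+\la$ in the first case and $H-\la$ in the second.
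\end{lemma}

\begin{proof}
Differentiating $u=0$ along $\del\Si$ shows that $\mu$ is a principal direction. Parametrise $\Si$ conformally by $(t,\vartheta)\in[-T,T]\times\bbS^1$, with metric $e^{2\omega}(dt^2+d\vartheta^2)$ and second fundamental form $h$. The function $\frac12(h_{tt}-h_{\vartheta\vartheta})-ih_{t\vartheta}$ is holomorphic and real on the boundary, hence a real constant. It is not zero, since a plane or a sphere cannot meet $\bbS^2$ transversally in two disjoint curves. Its sign decides between the two alternatives, and its modulus is
\begin{equation}\label{gamma}
\la e^{2\omega}=\gamma>0.
\end{equation}
Now \eqref{Simons} follows, because $-\Delta\omega$ is the Gauss curvature $H^2-\la^2$, and $\n_\mu\omega$ is the geodesic curvature of $\del\Si$ in $\Si$, which is $1$. The geodesic curvature of $\del\Si$ in $\bbS^2$ is $\ip{\cW v}{v}$ for a unit vector $v$ tangent to $\del\Si$.
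\end{proof}

The function $u+H\s$ in the next proof was used by Wang-Xia \cite{WangXia} in the stability problem.

\begin{lemma}\label{Hull}
There holds $u+\ka_1\s>0$ in $\Si\setminus\del\Si$.
\end{lemma}

\begin{proof}
Let $U=u+H\s$. From \eqref{Basic} with $y=0$ we get
\[\n\s=-x^\top,\qquad\Delta\s=2Hu-2,\qquad\n U=\oW x^\top,\qquad\Delta U=-2\la^2u.\]
Both $U$ and $\s$ vanish on $\del\Si$, so $Q=-U/(\la\s)$ extends continuously to $\del\Si$, with value $\ip{\oW\mu}{\mu}/\la=\pm1$. We have to show that $Q<1$ in the interior. Otherwise $Q$ attains its maximum at an interior point, with $Q\geq1$. At this point \eqref{Simons} gives
\[0\geq\Delta\log Q=\frac2\s+2H\la\Big(Q-\frac1Q\Big)+\frac{|x^\top|^2}{\s^2}\Big(1-\frac1{Q^2}\Big)>0,\]
a contradiction.
\end{proof}

\subsection*{The boundary of a bridge}
We use the following classical fact, which goes back to H.~Kneser and Pestov-Ionin; see \cite{PZ} for a short proof. \emph{The closed region bounded by a smooth simple closed plane curve contains one of the osculating circles of the curve, and hence the disk bounded by it.} By stereographic projection, every smoothly bounded closed disk in $\bbS^2$ contains a round disk which osculates its boundary.

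\begin{prop}\label{Bridge}
If $\Si$ is a bridge, then $\oW\mu=-\la\mu$ along $\del\Si$.
\end{prop}

\begin{proof}
Otherwise the geodesic curvature of $\del\Si$ is less than $H$ everywhere. By the quoted fact, each of the two open disks of $\hS\cap\bbS^2$ then contains a closed round disk of radius $\arccot H$. For $H=0$ we obtain two disjoint closed hemispheres, which is absurd.

Let $H>0$ and let $e\in\bbS^2$ be the centre of one of these round disks. For $0<R\leq1/H$ consider the closed ball of radius $R$ about $\sqrt{1+R^2}\,e$. Its trace on $\bbS^2$ is the disk of radius $\arctan R$ about $e$, so it does not meet $\del\Si$. For small $R$ its intersection with $\bar\B^3$ lies in $\hS$. If it met $\Si$ for a first value $R\leq1/H$, then at the point of contact $\nu$ would be its outward normal, and hence
\[\ka_1\leq1/R,\qquad u=-\s/R.\]
This contradicts Lemma~\ref{Hull}. Thus the ball with $R=1/H$ is disjoint from $\Si$.

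Keep this radius and move the centre $o$ along a segment towards a point of $\Si$, until the ball first meets $\Si$, say at $y$. Then $|o|^2<1+R^2$, and $y$ minimises the distance from $o$ on $\Si$. If $y\in\del\Si$, then
\[\n_\mu|y-o|^2=1+R^2-|o|^2>0,\]
which is impossible at a minimum. If $y$ is an interior point, then the ball touches $\Si$ from within $\hS$, so $\ka_1(y)\leq H$. This contradicts $\la>0$.
\end{proof}

\section{The two-point function}\label{TwoPoint}
In this section we assume
\begin{equation}\label{Sign}
\oW\mu=-\la\mu\quad\text{along }\del\Si.
\end{equation}
By Lemma~\ref{Hopf} this is equivalent to the hypothesis of Theorem~\ref{Ineq}.

\subsection*{The profile}
Let $a>0$. Define $K=K(\vr)\geq1$ and $P=P_a(\vr)$ for $\vr\geq0$ by
\begin{equation}\label{Profile}
\vr=a\,\frac{(K-1)^2(2K+1)}{K^2},\qquad P=a\,\frac{(K-1)^2(K+2)}{K}.
\end{equation}
Since $d\vr/dK=2a(1-K^{-3})$, the function $K$ is increasing, and smooth for $\vr>0$. Primes on functions of $\vr$ denote derivatives with respect to $\vr$. Differentiation gives $P'=K$ and
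\begin{equation}\label{kp}
k:=\frac{2\vr P''}{P'}=\frac{(K-1)(2K+1)}{K^2+K+1},\qquad p:=\frac{2\vr P'}{P}=\frac{2(2K+1)}{K+2}.
\end{equation}
For $\vr>0$ we have $0<k<2<p<4$, the function $k$ is increasing, and
\begin{equation}\label{Chain}
2\vr\frac{d}{d\vr}=kK\frac{d}{dK}.
\end{equation}
Moreover $P/\vr=1+\frac{K^2-1}{2K+1}$ and $\vr\leq3a(K-1)^2$. Hence $P_a(\vr)$ decreases in $a$, and
\begin{equation}\label{Limits}
P_a(\vr)\geq\vr+\frac{\vr^{3/2}}{\sqrt{12a}},\qquad\lim_{a\to\infty}P_a(\vr)=\vr.
\end{equation}

To keep the zeros away from the diagonal we perturb \eqref{Z-intro} slightly. Fix a smooth function $f\geq1$ on $\Si$ with
\begin{equation}\label{f}
\n_\mu f>f\ \text{ along }\del\Si,\qquad\Delta f<0\ \text{ at all critical points of }\la.
\end{equation}
Such a function exists, because by \eqref{Simons} there are no critical points of $\la$ near $\del\Si$. For instance, take the solution of $\Delta f_0=-1$, $f_0|_{\del\Si}=1$, and add a large multiple of a non-negative function which equals $e^{-2\s}$ near $\del\Si$ and vanishes near the critical points. For $\delta\geq0$ we set $\La=\la e^{\delta f}$ and
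\[Z(x,y)=Z_{a,\delta}(x,y)=H\vr+\La(x)P_a(\vr)-\ell,\qquad x\in\Si,\ y\in\R^3.\]
As a function of $y$, $Z$ is strictly convex, with
\begin{equation}\label{Dy}
\bn Z=\nu(x)+(H+\La K)(y-x).
\end{equation}

\emph{For the rest of this section we assume that $\delta>0$ and that $Z\geq0$ on $\Si\times\Si$.} A \emph{contact pair} is a zero $(x,y)\in\Si\times\Si$ of $Z$ with $x\neq y$. The set
\[E_x=\{y\in\bar\B^3\colon Z(x,y)<0\}\]
is convex and disjoint from $\Si$. For small $t>0$ it contains $x-t\nu$ if $x$ is interior, and $x-t(\nu+x)$ if $x\in\del\Si$. Therefore
\begin{equation}\label{Egg}
E_x\subset\hS.
\end{equation}

\subsection*{Barriers}
We introduce the following functions of $\vr$:
\[\eta=1-\frac1K,\qquad\theta=\frac{K-1}{(K+1)(2K+1)},\qquad G=K(K+1),\]
\begin{equation}\label{S}
S=\theta\vr=\frac{2P}{K+1}-\vr,\qquad\beta=GS=K\vr-P.
\end{equation}
From \eqref{Profile}--\eqref{Chain} we find, for $\vr>0$,
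\begin{equation}\label{Facts}
\begin{gathered}
\theta<\frac1{13},\qquad\theta\leq\frac\eta3=\frac{\beta}{P+2\beta},\\
S'=\frac{k}{(K+1)^2}\geq\frac{3\theta}{K+1},\qquad\frac{\vr\beta'}{\beta}=\frac{(2K+1)^2}{2(K^2+K+1)}<2.
\end{gathered}
\end{equation}
For points of $\bar\B^3$ we have $\vr\leq2$, so that $S<\frac16$ and $\beta\leq K$.

\begin{prop}\label{Barrier}
If $(x,y)$ is a contact pair and $x\in\del\Si$, then $\s(y)\geq S(\vr)$.
\end{prop}

\begin{proof}
Fix $x\in\del\Si$, so that $\La=\La(x)$ is a constant. We regard $\vr$, $\ell$, $Z$ and $\s=\s(y)$ as functions of a variable point $y\in\bar\B^3$. Then
\[\ell=-\ip{y}{\nu(x)},\qquad\ip{y}{y-x}=\vr-\s,\qquad\vr\leq1+|y|^2=2-2\s.\]
Let
\[\xi=S(\vr)-\s,\qquad\psi(\xi)=\int_0^{\max(\xi,0)}\frac{t\,dt}{1+2t},\qquad B=G(\vr)\,\psi(\xi).\]
It suffices to prove that $F:=Z-\La B$ is non-negative on $\Si$.

(i) We first estimate $\bn F$ on the set
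\[\mathcal R=\{y\in\bar\B^3\colon F<0\leq Z\}.\]
On $\mathcal R$ we have $0\leq\s<S$, the function $F$ is smooth, and
\[\bn B=B_1\,y+B_2\,(y-x),\qquad B_1=G\psi'>0,\qquad B_2=GS'\psi'+G'\psi>0.\]
Put $\zeta=Z/\La$. Since $\psi\leq\xi\psi'\leq S\psi'$, we have $B_2\leq\beta'\psi'$, and hence
\begin{equation}\label{B12}
(1+2\xi)B_1=\beta-G\s,\qquad\vr B_2<2SB_1,\qquad0\leq\zeta\leq\xi B_1.
\end{equation}
In particular $B_1\leq\beta\leq K$ and $B_2\leq K/2$. Using $\ell=H\vr+\La(P-\zeta)$ we compute
\[\ip{\bn F}{y-x}=H\vr+\La n_1,\qquad\ip{\bn F}{y}=-H\s+\La n_2,\]
where
\begin{align*}
n_1&=P+2\beta+\zeta-2\vr B_2-(\vr-\s)B_1,\\
n_2&=\beta+\zeta-K\s-(\vr-\s)B_2-(1-2\s)B_1.
\end{align*}
By \eqref{B12},
\begin{align*}
n_2&>\beta-K\s-(1+2\xi)B_1=K^2\s\geq0,\\
n_2+\zeta&\leq\beta-(1-2S)B_1\leq\beta,\\
n_1-2n_2&=P-\zeta+\s(2K-2B_2-B_1)+(2-2\s-\vr)B_1\geq P-\zeta.
\end{align*}
As $\zeta<\beta<P$, this yields $0<\frac{n_2}{n_1-2n_2}\leq\frac{\beta-\zeta}{P-\zeta}\leq\frac\beta P$. Thus $n_1>0$ and $0<n_2/n_1\leq\eta/3$. Since also $\s/\vr\leq\theta\leq\eta/3$, we conclude that on $\mathcal R$
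\begin{equation}\label{Grad}
\begin{gathered}
\ip{\bn F}{y-x}>0,\qquad\left|\ip{\bn F}{y}\right|\leq\frac\eta3\ip{\bn F}{y-x},\\
\ip{\bn F}{y}>0\quad\text{if }|y|=1.
\end{gathered}
\end{equation}
Finally, $V=\nu(x)+\frac\ell\vr(y-x)$ is a unit vector, $\ell>0$ and $\vr B_2\leq\beta$. Hence
\begin{equation}\label{Norm}
|\bn F|\geq\ip{\bn F}{V}=1+\frac{\La\ell}{\vr}\big(\beta+\zeta-\vr B_2+\s B_1\big)\geq1.
\end{equation}

(ii) Suppose that $F|_\Si$ has a negative minimum at $y$. Then $y\in\mathcal R$. By the last inequality in \eqref{Grad}, $y$ is not on $\del\Si$, so $\bn F$ is parallel to $\nu(y)$.

We claim that they point in the same direction. Follow the segment from $y$ to $x$. By convexity, and since $\ell>0$, it consists of a closed initial part on which $Z\geq0$ and a non-empty open part in $E_x$. On the initial part $F$ decreases strictly by \eqref{Grad}, so this part meets $\Si$ only in $y$. By \eqref{Egg} the whole open segment lies in $\hS$. Thus $\ip{y-x}{\nu(y)}\geq0$, and the claim follows from \eqref{Grad}.

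Define $s\in[0,1]$ by $\ip{y-x}{\nu(y)}=\sqrt{2\vr}\,s$ and let $c^2=1-s^2$. From \eqref{Laplace} and \eqref{Norm} we obtain
\begin{equation}\label{Barrier-1}
0\leq\La^{-1}\Delta F\leq K(2+kc^2)-\tr_\Si\bn^2B.
\end{equation}

(iii) We estimate the last term from below. At $y$ we have $\n\vr=(y-x)^\top$, $\n\xi=y^\top+S'\n\vr$ and
\[\tr_\Si\bn^2B=G\psi''|\n\xi|^2+\psi'\big(2G+G\tr_\Si\bn^2S+2G'\ip{\n\vr}{\n\xi}\big)+\psi\tr_\Si\bn^2G.\]
By \eqref{Grad}, $|\ip{y}{\nu(y)}|\leq\frac\eta3\sqrt{2\vr}\,s$, and therefore
\begin{equation}\label{Tangential}
\begin{aligned}
|y^\top|^2&\geq1+2\xi-2\vr\big(\theta+\tfrac19\eta^2s^2\big),\\
\ip{y^\top}{\n\vr}&\geq\vr\big(1-\theta-\tfrac23\eta s^2\big)\geq\vr/K.
\end{aligned}
\end{equation}
The function $2\vr G'=kK(2K+1)$ is positive and increasing, so
\[\tr_\Si\bn^2G=2s^2G'+2c^2(\vr G')'\geq0.\]
Since $k$ is increasing, \eqref{Chain} gives $2\vr S''\geq-2k^2K(K+1)^{-3}\geq-4S'$. Hence
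\[G\tr_\Si\bn^2S=G(2S'+2\vr S''c^2)\geq-2GS'\geq-2k.\]
On the other hand, $2G'\ip{\n\vr}{\n\xi}\geq k(2K+1)\geq2k$ by \eqref{Tangential}. In view of $(1+2\xi)\psi''+2\psi'=1$ and \eqref{Tangential}, we arrive at
\[\tr_\Si\bn^2B\geq G\big(\psi''|\n\xi|^2+2\psi'\big)\geq G\big(1-2\vr\,\psi''\,\Theta\big),\]
where
\begin{equation}\label{Theta}
\Theta=\theta+\tfrac19\eta^2s^2-S'\big(1-\theta-\tfrac23\eta s^2\big).
\end{equation}
Now \eqref{Barrier-1} implies
\[K-1-kc^2\leq2\vr\,\psi''\,(K+1)\Theta.\]
Since $0<2\vr\psi''\leq4$, this contradicts Lemma~\ref{Alg1}.
\end{proof}

\subsection*{Contact at the boundary}

\begin{prop}\label{Boundary}
If $(x,y)$ is a contact pair, then neither $x$ nor $y$ lies on $\del\Si$.
\end{prop}

\begin{proof}
At a minimum of $Z$ the outward conormal derivatives are non-positive. If $y\in\del\Si$, then $\ip{y}{y-x}=\vr+\s(x)$. By \eqref{Dy}, $Z=0$ and Lemma~\ref{Hull}, the conormal derivative in $y$ is
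\[\ip{\bn Z}{y}=u(x)+(H+\La K)\s(x)+\La\beta>0.\]
Hence $y\notin\del\Si$. If $x\in\del\Si$, then Proposition~\ref{Barrier} and \eqref{S} give
\[\ip{x-y}{x}=\vr+\s(y)\geq\frac{2P}{K+1}.\]
By \eqref{Simons}, \eqref{Sign} and \eqref{f}, the conormal derivative in $x$ is
\begin{align*}
\n_\mu Z&=\La P(\delta\n_\mu f-2)+(\La K+\la)\ip{x-y}{x}\\
&\geq\La P\Big(\delta\n_\mu f-\frac{2(1-e^{-\delta f})}{K+1}\Big)\geq\delta\La P(\n_\mu f-f)>0.
\end{align*}
Hence $x\notin\del\Si$.
\end{proof}

\subsection*{Contact in the interior}

\begin{prop}\label{Interior}
Let $(x,y)$ be a contact pair and put $d=|x-y|$, $s=\ell/d$, $c=\sqrt{1-s^2}$. Then at $x$ there hold
\begin{equation}\label{First}
|\n\log\La|\leq\frac{8c}{d}
\end{equation}
and
\begin{equation}\label{Second}
c^2\Big(\frac{\eta^3}{135}+\frac{p}{K^2}\big(1-e^{-2\delta}\big)\Big)\leq\frac{\delta d^2}{p}\,\Delta f.
\end{equation}
\end{prop}

\begin{proof}
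By Proposition~\ref{Boundary}, $(x,y)$ is an interior minimum of $Z$. Unless indicated otherwise, geometric quantities are evaluated at $x$. Write
\[w=\frac{x-y}{d},\qquad\tau=\frac1K,\qquad j=1+(p-2)\frac{\La P}{\ell}.\]
Since $\ell=H\vr+\La P$, we have $s>0$ and
\begin{equation}\label{j}
1\leq j\leq p-1,\qquad(H+\La K)d=(1+j)s,\qquad(p-1-j)s^2=\tfrac12(p-2)H\ell.
\end{equation}

(i) \emph{First derivatives.} The gradient in $x$ is
\begin{equation}\label{Dx}
\n_xZ=P\n\La+(\La K-\oW)(x-y)^\top.
\end{equation}
It vanishes, so $|\n\log\La|\leq2Kdc/P=2pc/d$, which gives \eqref{First}.

Write $\nu=sw+cw^\perp$ with a unit vector $w^\perp$ orthogonal to $w$. By \eqref{Dy} and \eqref{j}, $\bn Z=-jsw+cw^\perp$, and this vector is normal to $\Si$ at $y$. By strict convexity the open segment between $x$ and $y$ lies in $E_x\subset\hS$, so $\ip{w}{\nu(y)}\leq0$. Thus
\[\bn Z=b\,\nu(y),\qquad b=\sqrt{c^2+j^2s^2}\in[1,j].\]
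We use the orthonormal bases $(e_1,e_2)$ of $T_x\Si$ and $(\tilde e_1,\tilde e_2)$ of $T_y\Si$ given by
\[e_1=cw-sw^\perp,\qquad\tilde e_1=-\tfrac1b\big(cw+jsw^\perp\big),\qquad e_2=\tilde e_2=w\times w^\perp.\]

(ii) \emph{The Laplacian in $x$.} From \eqref{Basic} and \eqref{Simons},
\begin{align*}
\Delta_xZ&=P\Delta\La+2K\ip{\n\La}{x-y}+\La K(2+kc^2)-2H\La K\ell+2\la^2\ell,\\
\Delta\La&=\La^{-1}|\n\La|^2+\La\big(2H^2-2\la^2+\delta\Delta f\big).
\end{align*}
Since \eqref{Dx} vanishes, $|P\n\La+\La K(x-y)^\top|=\la dc$. The gradient terms therefore add up to
\[\frac P\La|\n\La|^2+2K\ip{\n\La}{x-y}=\frac{(\la^2-\La^2K^2)d^2c^2}{\La P}=-\La Kp\big(1-\tau^2e^{-2\delta f}\big)c^2.\]
For the curvature terms we use $\ell-\La P=H\vr$ and $\la\vr\leq\La P$:
\begin{align*}
2\La P(H^2-\la^2)+2\la^2\ell-2H\La K\ell&=2H\big(H\La P+\la^2\vr-\La K\ell\big)\\
&\leq2H\La\ell\Big(\frac P\vr-K\Big)=-\La K\,\frac4p(p-1-j)s^2.
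\end{align*}
Altogether, as $f\geq1$,
\begin{equation}\label{Lx}
\frac{\Delta_xZ}{\La K}\leq X-p\tau^2\big(1-e^{-2\delta}\big)c^2+\frac{\delta d^2}{p}\Delta f,
\end{equation}
where
\begin{equation}\label{X}
X=2-\big(p(1-\tau^2)-k\big)c^2-\frac4p(p-1-j)s^2.
\end{equation}

(iii) \emph{The Laplacian in $y$.} By \eqref{Laplace},
\begin{equation}\label{Y}
\Delta_yZ=\La KY+2H(1-b)\leq\La KY,\qquad Y=2+\frac{kc^2}{b^2}.
\end{equation}

(iv) \emph{Mixed derivatives.} Let $e\in T_x\Si$ and $\tilde e\in T_y\Si$. We differentiate \eqref{Dx} in $y$ and then eliminate $\n\La$ by means of $\n_xZ=0$. The result is
\[\del_{\tilde e}\del_eZ=-\ip{\tilde e-p\ip{w}{\tilde e}w}{(\La K-\oW)e}-\La Kk\ip we\ip{w}{\tilde e}.\]
The projection of $\tilde e_1-p\ip{w}{\tilde e_1}w$ to $T_x\Si$ is $\frac gbe_1$, where
\[g=(p-1)c^2+js^2\geq j\geq b.\]
Since $\oW$ is trace-free and $\la\leq\La=\tau\La K$, we obtain
\[\sum_{i=1}^2\del_{\tilde e_i}\del_{e_i}Z=-\La K\Big(1+\frac{g-kc^2}{b}\Big)+\Big(\frac gb-1\Big)\ip{\oW e_1}{e_1}\leq-\La KM,\]
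where
\begin{equation}\label{M}
M=2+\frac{\eta(g-b)-kc^2}{b}>0.
\end{equation}

(v) The Hessian of $Z$ on $\Si\times\Si$ is non-negative at $(x,y)$. Evaluate it on the vectors $(e_i,\frac MY\tilde e_i)$ and sum over $i$. By (iii), (iv) and Lemma~\ref{Alg2},
\[\frac{\Delta_xZ}{\La K}\geq\frac{M^2}{Y}\geq X+\frac{\eta^3}{135}c^2.\]
Comparison with \eqref{Lx} gives \eqref{Second}.
\end{proof}

\section{Proof of the main results}\label{Proofs}

\subsection*{Proof of Theorem~\ref{Ineq}}
(i) Since $\Si$ is compact, smooth and embedded, Taylor's formula gives a constant $C_0$ with
\begin{equation}\label{Taylor}
\ell\leq\ka_1(x)\vr+C_0\vr^{3/2}\quad\text{on }\Si\times\Si.
\end{equation}
By \eqref{Limits},
\begin{equation}\label{Start}
Z_{a,\delta}\geq(\La-\la)\vr+\Big(\frac1{\sqrt{12a}}-C_0\Big)\vr^{3/2}.
\end{equation}
Hence there is $a_0>0$ such that $Z_{a_0,\delta}\geq0$ on $\Si\times\Si$ for all $\delta\geq0$.

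(ii) Fix any $a_1>a_0$. We claim that $Z_{a_1,\delta}\geq0$ on $\Si\times\Si$ for all small $\delta>0$. Suppose that this fails along a sequence $\delta\to0$. For each such $\delta$, let $a\in[a_0,a_1)$ be the largest number with $Z_{a,\delta}\geq0$ on $\Si\times\Si$. By \eqref{Start} there is a neighbourhood of the diagonal on which $Z_{a',\delta}\geq0$ for every $a'>0$. Hence $Z_{a,\delta}$ has a contact pair $(x,y)$, and Proposition~\ref{Interior} applies. In what follows $C$ denotes constants independent of $\delta$.

By \eqref{Second}, the point $x$ lies in the compact set $\{\Delta f\geq0\}$, which by \eqref{f} contains no critical point of $\la$. For small $\delta$, therefore, $|\n\log\La|\geq C^{-1}$ at $x$, and \eqref{First} gives $0<d\leq Cc$. Now \eqref{Second} implies $\eta^3\leq C\delta$, so that $K\to1$. Since $a\leq a_1$, it follows from \eqref{Profile} that $d\to0$. By \eqref{Taylor} we have $0<s\leq Cd$, and thus $c\to1$. Using \eqref{Second} once more,
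\[\frac{pc^2}{K^2}\cdot\frac{1-e^{-2\delta}}{\delta}\leq Cd^2.\]
The left hand side tends to $4$ and the right hand side to $0$. This contradiction proves the claim.

(iii) Letting $\delta\to0$ and then $a_1\to\infty$, we obtain $\ell\leq(H+\la)\vr$ from \eqref{Limits}. This is \eqref{Noncollapse}.\qed

\subsection*{Proof of Theorem~\ref{Main} and Corollary~\ref{Main-Cor}}
By Proposition~\ref{Bridge} every bridge satisfies \eqref{Sign}, which is equivalent to the curvature condition in Corollary~\ref{Main-Cor}. It remains to show that an annulus with \eqref{Sign} is a bridge of the form described in Theorem~\ref{Main}.

(i) Let $x$ be an interior point and $v$ a unit principal vector for $\ka_1$ at $x$. Along the geodesic $y(t)$ of $\Si$ with $y(0)=x$ and $y'(0)=v$ there holds
\[\ka_1(x)\vr-\ell=-\tfrac16(\n_v\ka_1)\,t^3+O(t^4).\]
By Theorem~\ref{Ineq} this is non-negative for both signs of $t$, so $\n_v\la=0$.

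In the coordinates of Lemma~\ref{Hopf}, \eqref{Sign} means that $\del_\vartheta$ is the principal direction for $\ka_1$. Hence $\la$, and by \eqref{gamma} both fundamental forms, are independent of $\vartheta$. By Bonnet's theorem the translations in $\vartheta$ are induced by a periodic one-parameter group of rigid motions, that is, by the rotations about a line. The boundary curves are circles on $\bbS^2$ around this line, so the line passes through the origin.

(ii) Both circles have geodesic curvature $\ka_1>0$. Thus near each of them $\hS$ lies on the side of the smaller disk. If $\Si$ were a ring, the two disjoint disks outside $\hS$ would each be larger than a hemisphere. Hence $\Si$ is a bridge.

(iii) Let $(r,z)$ be the profile curve, parametrised by arclength such that $\nu=(\dot z,-\dot r)$. Then $r=e^\omega$ and $\ka_1=\dot z/r$, so \eqref{gamma} reads
\[r\dot z-Hr^2=\gamma>0.\]
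This is the first integral of Delaunay's equation. It describes a catenoid if $H=0$, and an unduloid if $H>0$. On the boundary circles $r=\sin\alpha_i$ and $\ka_1=\cot\alpha_i$. With $\alpha_0=\arccot H$ we get
\[\sin\alpha_i\,\sin(\alpha_0-\alpha_i)=\gamma\sin\alpha_0,\qquad i=1,2.\]
Therefore $\alpha_i<\alpha_0$, and $\alpha_1=\alpha_2$ or $\alpha_1+\alpha_2=\alpha_0$.

If $H=0$, then $\gamma=\sin\alpha_i\cos\alpha_i$, and the height of the piece of catenoid is
\[\cos\alpha_1+\cos\alpha_2=\gamma\big(\arsinh\tan\alpha_1+\arsinh\tan\alpha_2\big)<\sin^2\alpha_1+\sin^2\alpha_2.\]
This excludes $\alpha_1+\alpha_2=\pi/2$. So $\alpha_1=\alpha_2$, the catenoid is centred at the origin, and $\Si$ is the critical catenoid.\qed

\section{Appendix A. Two elementary inequalities}
Throughout, $K>1$ and $c,s\geq0$ with $c^2+s^2=1$. The quantities $k$, $p$, $\eta$, $\theta$ and $S'$ are the functions of $K$ given in Section~\ref{TwoPoint}.

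\begin{lemma}\label{Alg1}
With $\Theta$ as in \eqref{Theta}, there holds
\[4(K+1)\max(\Theta,0)<K-1-kc^2.\]
\end{lemma}

\begin{proof}
The right hand side is positive, because
\[K-1-k=\frac{K(K-1)^2}{K^2+K+1}.\]
Both it and $\Theta$ are affine in $s^2$, so it suffices to bound $\Theta$ for $s=0$ and $s=1$. We use \eqref{Facts}.

For $s=0$ we have $S'(1-\theta)\geq\frac{5\theta}{2(K+1)}$, and hence
\[4(K+1)\Theta\leq\frac{2(K-1)(2K-3)}{(K+1)(2K+1)}.\]
This is non-positive for $K\leq\frac32$. For $K>\frac32$ it is less than $K-1-k$, since
\[K(K^2-1)(2K+1)-2(2K-3)(K^2+K+1)=K^3(2K-3)+K+6>0.\]

For $s=1$ we have $1-\theta-\frac23\eta\geq\frac1K$, and hence
\[\frac{4(K+1)\Theta}{K-1}\leq\frac{4(K^2+K-3)}{K(K+1)(2K+1)}+\frac{4(K^2-1)}{9K^2}<\frac12+\frac49<1.\]
Here we used
\[K(K+1)(2K+1)-8(K^2+K-3)=(K-2)^2(2K+3)+3(4-K)>0.\qedhere\]
\end{proof}

\begin{lemma}\label{Alg2}
Let $1\leq j\leq p-1$, $b=\sqrt{c^2+j^2s^2}$, $g=(p-1)c^2+js^2$ and $\tau=1/K$. Then the quantities $X,Y,M$ of \eqref{X}, \eqref{Y} and \eqref{M} satisfy
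\[\frac{M^2}{Y}\geq X+\frac{\eta^3}{135}c^2.\]
\end{lemma}

\begin{proof}
(i) We begin with quantities which depend on $\tau\in(0,1)$ only. Put
\[\Pi=1+\tau+\tau^2,\qquad q=p-2,\qquad m=p-1,\qquad n=p(1-\tau^2)-k.\]
Then $\eta=1-\tau$ and
\[k=\frac{\eta(2+\tau)}{\Pi},\quad p=\frac{2(2+\tau)}{1+2\tau},\quad q=\frac{2\eta}{1+2\tau},\quad m=\frac3{1+2\tau},\quad n=k(1+p\tau^2).\]
Since $\eta\Pi<1$, we have $k>\eta q$. From $n+k-2\eta q=q\tau(5+\tau)$ we obtain
\[\Xi:=\frac{(k-\eta q)^2+nk}{pq}=\frac{\eta^3}{2+\tau}+\eta\tau\,\frac{(5+\tau)(1+2\tau)}{2\Pi}\leq\frac{\eta^2}2+\frac72\eta\tau=\frac\eta2(1+6\tau).\]
We need the following three facts:
\begin{gather}
\Xi\leq\eta q+2(n-k),\label{A1}\\
mp\,\Xi\leq2(2+k),\label{A2}\\
\Phi_0:=4\eta q-6k+2n+pq\,\Xi=\frac{2\eta^3(2+\tau^2)}{(1+2\tau)^2\,\Pi}\geq\frac4{27}\eta^3.\label{A3}
\end{gather}
For \eqref{A1}, note that $(2+\tau)^2\geq3\Pi$, so
\[\eta q+2kp\tau^2\geq\frac{\eta(2\eta+12\tau^2)}{1+2\tau}=\frac\eta2\Big(1+6\tau+\frac{3(1-2\tau)^2}{1+2\tau}\Big).\]
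For \eqref{A2}, use $14\tau^2-7\tau+2>0$ to get
\[mp\,\Xi\leq\frac{3\eta(2+\tau)(1+6\tau)}{(1+2\tau)^2}\leq8\eta\leq\frac8\Pi\leq2(2+k).\]
For \eqref{A3}, write $\Phi_0=4\eta q-4k+2kp\tau^2+\eta^2q^2+kq\tau(5+\tau)$. After multiplication by $(1+2\tau)^2\Pi/(2\eta)$ this becomes
\begin{align*}
&4(1-\tau^3)(1+2\tau)-2(2+\tau)(1+2\tau)^2+2\tau^2(2+\tau)^2(1+2\tau)\\
&\qquad+2\eta^2(1-\tau^3)+\eta\tau(5+\tau)(2+\tau)(1+2\tau)=\eta^2(2+\tau^2).
\end{align*}

(ii) Since $j^2-b^2=(j^2-1)c^2$, we have $g-b=c^2\chi$ with
\[\chi=q-\frac{(j-1)(b-1)}{j+b}.\]
From $1\leq b\leq j\leq1+q$ it follows that
\[\chi\leq q,\qquad b\chi\geq q+\tfrac q2(b-1).\]
Now $bM=2b-c^2(k-\eta\chi)$ and $b^2Y=2b^2+kc^2$. Expanding gives
\[b^2\big(M^2-(2-nc^2)Y\big)=c^2\Phi,\]
where
\begin{align*}
\Phi&=4\eta b\chi-4bk-2k+2nb^2+c^2\big((k-\eta\chi)^2+nk\big)\\
&\geq\Phi_0+(b-1)(2\eta q-4k)+2n(b^2-1)-s^2pq\,\Xi.
\end{align*}
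Let $\varepsilon=(m-j)s^2\geq0$. Then
\[s^2pq=s^2(m^2-1)=b^2-1+(m+j)\varepsilon\leq b^2-1+2m\varepsilon.\]
By \eqref{A1} we have $2n-\Xi\geq2k-\eta q>0$, and so
\[\Phi\geq\Phi_0+(b-1)\big(2\eta q-4k+(b+1)(2n-\Xi)\big)-2m\Xi\varepsilon\geq\Phi_0-2m\Xi\varepsilon.\]
Finally, $X=2-nc^2-4\varepsilon/p$ and $b^2Y\geq(2+k)c^2$. By \eqref{A2},
\[b^2(M^2-XY)\geq c^2\Phi_0+c^2\varepsilon\Big(\frac{4(2+k)}{p}-2m\Xi\Big)\geq c^2\Phi_0.\]
The lemma follows from \eqref{A3} and $b^2Y\leq20$.
\end{proof}

\end{document}
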